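\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks,citecolor=cyan]{hyperref}

\def\R{{\mathbb{R}}}
\def\bE{{\mathbb{E}}}
\def\cE{{\mathscr{E}}}
\def\cH{{\mathscr{H}}}
\def\cR{{\mathscr{R}}}
\def\ve{\varepsilon}
\def\lec{\lesssim}
\def\gec{\gtrsim}
\def\one{\mathbf{1}}
\renewcommand{\d}{{\partial}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp flatness exponents for harmonic measure]{The theorems of Makarov and Wolff in higher dimensions: sharp flatness exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

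\begin{abstract}
Let $\theta(x,r)$ measure how far a domain $\Omega\subseteq\R^{d+1}$ is from a half-space in $B(x,r)$. We prove that, for every domain, the local dimension of harmonic measure differs from $d$ by at most $C\limsup_{r\to0}\theta(x,r)^3$ almost everywhere. Harmonic measure is carried by a set of $\sigma$-finite $\cH^d$-measure where $\int_0^1\theta^4\,dr/r<\infty$, and it obeys Makarov's iterated logarithm bound where $\int_0^1\theta^6\,dr/r<\infty$. The exponents $3$, $4$ and $6$ are optimal for every $d\geq2$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper asks how far the harmonic measure $\omega$ of a domain $\Omega\subseteq\R^{d+1}$ can be from being $d$-dimensional. Write
\[
\Theta(x,r)=\frac{\omega(B(x,r))}{r^d}.
\]
In the plane the answers are classical. Makarov \cite{Mak85} proved that $\dim\omega=1$ for simply connected domains. For a quasidisk, his law of the iterated logarithm says that for $\omega$-a.e. $x$ and all small $r$,
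\begin{equation}\label{e:mak}
|\log\Theta(x,r)|\leq C\sqrt{\log\tfrac1r\,\log\log\log\tfrac1r}.
\end{equation}
For arbitrary planar domains, Jones and Wolff \cite{JW88} showed that $\dim\omega\leq1$, and Wolff \cite{Wol93} that $\omega$ is carried by a set of $\sigma$-finite length. Behind these theorems is the fact that, for the Green function $u$, the function $\log|\nabla u|$ is harmonic away from the critical points. This is false for $d\geq2$, and so are the theorems. The snowflakes of Wolff \cite{Wol95} and of Lewis, Verchota and Vogel \cite{LVV05} have $\dim\omega>d$ or $\dim\omega<d$, although they can be as close to a half-space as one likes at all small scales.

Two kinds of results limit this failure. The first are universal upper bounds. Bourgain \cite{Bou87} showed that $\dim\omega\leq d+1-\ve_d$, and recently Colbrook and Sadeghi \cite{CS26} and Badger and Jain \cite{BJ26} showed that $\dim\omega<d+e^{-2}$. The second compare $\omega$ with the boundary. Azzam \cite{Azz20} proved that $\dim\omega<\dim\d\Omega$ if $\d\Omega$ is uniformly non-flat and Ahlfors regular of dimension $s\geq d$. See \cite{CT26} for quantitative estimates, and \cite{DJJ23,Tol24,CJT26} for $s<d$.

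Here we determine how much non-flatness is needed to break each of the planar theorems. For $x\in\d\Omega$ and $r>0$, let $\theta(x,r)$ be the least $t\in[0,1]$ for which there is a unit vector $e=e(x,r)$ with
\begin{equation}\label{e:theta}
\{y\in B(x,r):(y-x)\cdot e>tr\}\subseteq\Omega\cap B(x,r)\subseteq\{y:(y-x)\cdot e\geq-tr\}.
\end{equation}
This is a bilateral $\beta$-number which also records the side on which $\Omega$ lies. We say $\Omega$ is {\it $\delta$-Reifenberg flat} if there is $r_0>0$ so that $\theta(x,r)\leq\delta$ for all $x\in\d\Omega$ and $r\leq r_0$. Set
\[
\bar\theta(x)=\limsup_{r\to0}\theta(x,r),\qquad J_p(x,r)=\int_r^1\theta(x,t)^p\,\frac{dt}{t}.
\]

\begin{maintheorem}
For each $d\geq1$ there are $\delta_0>0$ and $C<\infty$ with the following property. Let $\Omega\subseteq\R^{d+1}$ be any domain with non-polar complement, and let $\omega$ be its harmonic measure.
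\begin{enumerate}
\item[(a)] For $\omega$-a.e. $x$ with $\bar\theta(x)<\delta_0$ there is $C_x<\infty$ so that for all $0<r<1$, with $J_p=J_p(x,r)$,
\begin{equation}\label{e:main}
|\log\Theta(x,r)|\leq CJ_3+C\sqrt{J_2\log\log(10+J_2)}+C_x.
\end{equation}
\item[(b)] For $\omega$-a.e. $x$ with $J_4(x,0)<\infty$,
\[
\limsup_{r\to0}\Theta(x,r)>0\quad\mbox{and}\quad\liminf_{r\to0}\Theta(x,r)<\infty.
\]
\end{enumerate}
\end{maintheorem}

\begin{corollary}\label{c:main}
The following hold for every such domain.
\begin{enumerate}
\item For $\omega$-a.e. $x$,
\[
\limsup_{r\to0}\Big|\frac{\log\omega(B(x,r))}{\log r}-d\Big|\leq C\,\bar\theta(x)^3.
\]
\item The restriction of $\omega$ to $\{x:J_4(x,0)<\infty\}$ is carried by a set of $\sigma$-finite $\cH^d$-measure.
\item Makarov's bound \eqref{e:mak} holds at $\omega$-a.e. $x$ with $J_6(x,0)<\infty$.
\end{enumerate}
\end{corollary}

The next theorem shows that the term $J_3$ in \eqref{e:main} does occur, with either sign.

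\begin{theorem}\label{t:sharp}
For each $d\geq2$ there are $c,\delta_1>0$ so that, given $0\leq a<1/4$ and $0<\delta<\delta_1$, there are bounded domains $\Omega^+,\Omega^-\subseteq\R^{d+1}$ with the following properties. For all small $r$,
\[
\sup_{x\in\d\Omega^\pm}\theta(x,r)\leq\delta\,(\log\tfrac1r)^{-a},
\]
and for $\omega_{\Omega^\pm}$-a.e. $x$ and all $r$ small enough depending on $x$,
\[
\pm\log\Theta(x,r)\leq-c\,\delta^3(\log\tfrac1r)^{1-3a}.
\]
\end{theorem}

We add a few comments. First, taking $1/p<a<1/4$ shows that part (2) of the corollary fails with $J_p$ in place of $J_4$ for every $p>4$. Taking $1/p<a<1/6$ shows that part (3) fails for every $p>6$. Taking $a=0$ determines the extremal dimensions of harmonic measure, up to constants, in the class containing Wolff's examples. For $d\geq2$ and small $\delta$, over all $\delta$-Reifenberg flat domains,
\begin{equation}\label{e:cubic}
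\sup\dim\omega-d\sim\delta^3\sim d-\inf\dim\omega.
\end{equation}

Secondly, the exponent governing the boundary itself is $2$. A $\delta$-Reifenberg flat boundary has dimension at most $d+C\delta^2$ \cite{MV90}, and von Koch type examples attain this order. Likewise, it is a bound on $J_2$ that gives rectifiability \cite{DT12}. To our knowledge, the best earlier versions of the upper bound in (1), and of (2), were the ones inherited from these facts, while the doubling estimates of Kenig and Toro \cite{KT97} give $\dim\omega\to d$ as $\delta\to0$. Note that \eqref{e:cubic} yields a dimension drop for every $\delta$-Reifenberg flat domain with $\dim\d\Omega>d+C\delta^3$, with no Ahlfors regularity or self-similarity.

Thirdly, by \cite[Theorem 1.1]{AHM16}, the measure in (2) splits further into a rectifiable part and a part carried by an $\cH^d$-null set, as it does in the plane.

The proof follows Makarov's plan of treating $L=\log|\nabla u|$ as a martingale. Its steps have size $\theta$. Its drift comes from $\Delta L$, which is minus the scalar curvature of the level surfaces of $u$ and has size $\theta^2$. Wolff \cite{Wol95} found that for a small perturbation of a half-space, the integral $\int L\,d\omega$ (used earlier by Carleson \cite{Car85}) changes only at third order. Our main step, Lemma \ref{l:div}, shows that such a cancellation survives when infinitely many scales interact: $\Delta L$ is the divergence of a field tangent to the level surfaces, up to an error of size $\theta^3$. We obtain this by inserting a truncated paraproduct into Minkowski's formula. We then use conservation of flux along a perturbation of the gradient lines of $u$. For the gradient lines themselves this device goes back to Brelot and Choquet \cite{BC51}, and it is central to \cite{BJ26}. The exponent $4$ is the one suggested by Girsanov's theorem, since $(\theta^3)^2/\theta^2=\theta^4$.

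The examples are a random variant of Wolff's snowflakes. Randomness removes the interactions between different bumps, so the ratio of consecutive scales can be independent of $\delta$. This is needed to reach the exact order in \eqref{e:cubic}.

Our results do not determine the supremum of $\dim\omega$ over all domains, which remains open. We also do not know whether the assumption $\bar\theta(x)<\delta_0$ can be removed from (a).

\section{Preliminaries}

Balls are open. Constants denoted by $c,C$, or implicit in $\lec$, $\sim$ and $O(\cdot)$, depend only on $d$ unless a subscript says otherwise. Surface measure on a smooth hypersurface is denoted by $\sigma$.

Let $z_0\in\Omega$ be the pole of $\omega$ and let $\rho(z)=\dist(z,\Omega^c)$. Let $u$ be the Green function with pole $z_0$, extended by zero and redefined on a polar set so that it is subharmonic away from $z_0$. Then (see \cite{AG01})
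\begin{equation}\label{e:riesz}
\int\phi\,d\omega=\int u\,\Delta\phi\quad\mbox{for }\phi\in C_c^\infty(\R^{d+1}\setminus\{z_0\}).
\end{equation}

The function $\theta$ is lower semicontinuous, and for $r\leq R$,
\begin{equation}\label{e:tilt}
\theta(x,r)\leq\frac Rr\theta(x,R),\qquad|e(x,r)-e(x,R)|\leq\frac{4R}{r}\theta(x,R).
\end{equation}
For the second bound, test \eqref{e:theta} at both scales on the point at distance $r/2$ from $x$ in the direction $e(x,r)-e(x,R)$. The first bound shows that $J_p(x,0)<\infty$ implies $\bar\theta(x)=0$.

We will use the following slowly varying majorant of $\theta$. For $0<r\leq1$, let
\[
\ve(x,r)=r^{1/10}+\sup_{r\leq t\leq1}(r/t)^{1/10}\theta(x,t).
\]
By \eqref{e:tilt},
\begin{equation}\label{e:slow}
\frac rR\,\ve(x,r)\leq\ve(x,R)\leq(R/r)^{1/10}\ve(x,r)\quad\mbox{for }r\leq R\leq1.
\end{equation}
Also by \eqref{e:tilt}, $\ve(x,r)^p\lec r^{p/10}+\int_r^2(r/t)^{p/10}\theta(x,t)^p\,dt/t$ for $2\leq p\leq4$. Hence Fubini's theorem gives
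\begin{equation}\label{e:hardy}
\int_r^1\ve(x,t)^p\,\frac{dt}t\lec1+J_p(x,r),\qquad2\leq p\leq4.
\end{equation}

\section{Flatness implies that the Green function is almost linear}

In this section and the next two, $\delta_0$ is a small constant depending on $d$, and $K\subseteq\d\Omega$ is a nonempty compact set such that, for some $0<r_0<\min\{1,\rho(z_0)/2\}$,
\begin{equation}\label{e:K}
\theta(x,r)\leq\delta_0\quad\mbox{for }x\in K,\ 0<r\leq r_0.
\end{equation}
Nothing is assumed at the other points of $\d\Omega$.

\begin{lemma}\label{l:linear}
There is $r_1\in(0,r_0)$, depending on $K$ and $u$, so that for $x\in K$ and $r\leq r_1$ we have $\ve(x,r)\leq2\delta_0$, and there is $a=a(x,r)>0$ with
\begin{equation}\label{e:linear}
\big|u(y)-a\,((y-x)\cdot e(x,r))_+\big|\lec\ve(x,r)\,ar\quad\mbox{for }y\in B(x,r).
\end{equation}
Moreover, $\Theta(x,r')\sim a$ for $r/1000\leq r'\leq r/2$.
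\end{lemma}

\begin{proof}
This is a standard improvement of flatness. Let $a(r)=\frac2ru(x+\frac r2e(x,r))$, and let $E(r)\,a(r)r$ be the supremum of the left side of \eqref{e:linear} with $a=a(r)$. We claim that if $100\delta_0\leq\lambda\leq1/10$ and $r\leq r_0$, then
\begin{equation}\label{e:improve}
E(\lambda r)\lec\Big(\lambda+\frac{\theta(x,r)}\lambda\Big)E(r)+\frac{\theta(x,r)}\lambda.
\end{equation}
Normalize so that $x=0$, $r=1$ and $a(1)=1$. Write $\theta=\theta(0,1)$, $E=E(1)$ and $t=y\cdot e(0,1)$. In the unit ball, $u$ is subharmonic, is at most $1+E$, and vanishes where $t<-\theta$. Comparison with the harmonic measure of the spherical part of $\d(B(0,1)\cap\{t>-\theta\})$ gives
\[
u\lec(1+E)\theta\quad\mbox{on }B(0,3/4)\cap\{t\leq\theta\}.
\]
In $U=B(0,3/4)\cap\{t>\theta\}$ the function $u-t$ is harmonic and bounded by $E$. By the last estimate, it differs by $O((1+E)\theta)$ from a harmonic function which is bounded by $E$ and vanishes on the flat side of $U$. Reflection and Taylor's formula give a number $b$ with $|b|\lec1+E$ and
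\[
|u-bt_+|\lec\eta:=\lambda^2E+(1+E)\theta\quad\mbox{on }B(0,\lambda).
\]
By \eqref{e:tilt}, we may replace $t$ by $y\cdot e(0,\lambda)$ here. Evaluating at $\frac\lambda2e(0,\lambda)$ gives $|a(\lambda)-b|\lec\eta/\lambda$, and so $a(\lambda)E(\lambda)\lec\eta/\lambda$. Harnack's inequality and Hopf's barrier give $u\gec t-\theta$ on $U\cap B(0,1/4)$. Thus $a(\lambda)\gec1$, and \eqref{e:improve} follows.

Choose $\lambda$ and then $\delta_0$ so that \eqref{e:improve} gives $E(\lambda r)\leq\lambda^{1/2}E(r)+C\theta(x,r)$. By compactness, $E(r)\leq E_0<\infty$ for all $x\in K$ and $\lambda r_0\leq r\leq r_0$. Iterating, we get
\[
E(r)\lec E_0(r/r_0)^{1/2}+\sum_{j\geq1,\ \lambda^{-j}r\leq r_0}\lambda^{j/2}\theta(x,\lambda^{-j}r).
\]
If $r_1$ is small and $r\leq r_1$, this is $\lec\ve(x,r)\leq2\delta_0$, which proves \eqref{e:linear}.

Let $P$ be the plane through $x$ normal to $e(x,r)$. By \eqref{e:riesz} and \eqref{e:linear}, for $\phi\in C_c^\infty(B(x,r))$,
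\[
\int\phi\,d\omega=a\int_P\phi\,d\sigma+O(\delta_0\,ar^{d+2}\|\Delta\phi\|_\infty).
\]
Taking bump functions above and below $\one_{B(x,r')}$ proves the last statement.
\end{proof}

In particular, $\omega$ is doubling on small balls centered on $K$. Fix a power of two $r_2\leq r_1/100$, let $d_K=\dist(\cdot,K)$, and define the sawtooth region
\[
\cR=\{z\in\Omega:d_K(z)<10\rho(z),\ d_K(z)<r_2^2\}.
\]
For $z\in\cR$, let
\[
\ve=\ve(z)=\inf\{\ve(x,\rho(z)):x\in K,\ |x-z|\leq20\rho(z)\},
\]
so that $\rho^{1/10}\leq\ve\leq2\delta_0$. Using the Hilbert--Schmidt norm for matrices, set
\[
g=|\nabla u|,\quad\nu=\frac{\nabla u}g,\quad L=\log g,\quad\ell=\frac ug,\quad q=\frac{|\nabla^2u|}g.
\]
Finally, let $\varphi_r$ be a standard radial mollifier supported in $B(0,r)$, and let
\[
F_r=\frac{\nabla(u*\varphi_r)}{\one_\Omega*\varphi_r}.
\]
By the mean value property, $F_r(z)=\nabla u(z)$ if $z\in\cR$ and $r\leq\rho(z)$.

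\begin{lemma}\label{l:F}
At every $z\in\cR$, for $\rho/2\leq r\leq r_2$ we have $F_r\neq0$ and
\begin{gather}
|F_{2r}-F_r|+r|\nabla F_r|\lec\min\{\delta_0,(r/\rho)^{1/10}\ve\}\,|F_r|,\label{e:F}\\
(r/\rho)^{-1/10}\lec|F_r|/g\lec(r/\rho)^{1/10}.\label{e:Fsize}
\end{gather}
Moreover,
\begin{equation}\label{e:q}
q\lec\ve/\rho,\qquad\ell=(1+O(\delta_0))\rho,\qquad\nabla\ell=\nu+O(\delta_0),
\end{equation}
and
\begin{equation}\label{e:gTheta}
g(z)\sim\Theta(x,\rho(z))\quad\mbox{if }x\in K,\ |x-z|\leq20\rho(z).
\end{equation}
\end{lemma}

\begin{proof}
Take $x$ as in \eqref{e:gTheta} and apply Lemma \ref{l:linear} to $B(x,100r)$, which contains $B(z,2r)$. Let $a$, $e$ and $\ve'=\ve(x,100r)$ be the corresponding quantities, and let $H=\{y:(y-x)\cdot e>0\}$. For $r\leq r'\leq2r$, by \eqref{e:linear} and \eqref{e:theta}, the functions
\[
\nabla(u*\varphi_{r'})-(\one_H*\varphi_{r'})\,ae\quad\mbox{and}\quad a\,(\one_\Omega-\one_H)*\varphi_{r'}
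\]
are $O(\ve'a)$ at $z$, and their gradients are $O(\ve'a/r)$. Since $z\in\Omega$, we have $\one_H*\varphi_{r'}(z)\geq1/4$. Therefore
\[
|F_{r'}-ae|+r|\nabla F_{r'}|\lec\ve'a.
\]
With \eqref{e:slow}, this gives \eqref{e:F}. It also gives $|F_{r'}|=(1+O(\delta_0))|F_r|$, and iterating this gives \eqref{e:Fsize}.

Now take $r=\rho/2$, so that $F_r=\nabla u$ near $z$. We get $q\lec\ve/\rho$ and $g=(1+O(\delta_0))a$, and hence \eqref{e:gTheta}. Both $u(z)/a$ and $\rho$ equal $(z-x)\cdot e+O(\delta_0\rho)$, which gives the estimate for $\ell$. Finally, $\nabla\ell=\nu-\ell\nabla L$ and $|\nabla L|\leq q$.
\end{proof}

\section{The curvature of the level surfaces is almost a divergence}

Since $u$ is harmonic in $\cR$,
\begin{equation}\label{e:bochner}
\Delta L=q^2-2|\nabla L|^2,
\end{equation}
which is $O(\ve^2/\rho^2)$. The next lemma gains a power of $\ve$.

\begin{lemma}\label{l:div}
There are a smooth vector field $X$ and a smooth function $f$ on $\cR$ so that
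\[
\Delta L=\dv X+f,\qquad X\cdot\nabla u=0,\qquad|X|\lec\ve^{1/2}q,\qquad|f|\lec\frac{\ve^2q}\rho.
\]
\end{lemma}

\begin{proof}
Let $P=I-\nu\otimes\nu$, and let $A=P(\nabla^2u)P/g$ be the second fundamental form of the level surfaces $\Sigma$ of $u$. Set
\[
T=(\tr A)P-A,\qquad S=T:A=(\tr A)^2-|A|^2,
\]
where the colon is the inner product of matrices. Since $\d_\nu L=-\tr A$, we have $q^2=|A|^2+2|P\nabla L|^2+(\tr A)^2$. Thus \eqref{e:bochner} reads $\Delta L=-S$.

By the Codazzi equations, $T$ is divergence free on each $\Sigma$. Hence, for any smooth vector field $Y$,
\[
\dv_\Sigma(TY)=T:\nabla Y-(\nu\cdot Y)S.
\]
This is the pointwise form of Minkowski's formula; see \cite{Rei73}. If $Z$ is tangent to the level surfaces, then $\dv(gZ)=g\dv_\Sigma Z$, because $\d_\nu\nu=P\nabla L$. Therefore $\Delta L=\dv X+f$, where
\[
X=gTY,\qquad f=-g\,T:\nabla Y+(g\,\nu\cdot Y-1)S.
\]
Write $w=1/g$. We have $T=PTP$, $|T|\lec q$ and $|S|\lec q\ve/\rho$. So it suffices to construct $Y$ with
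\begin{equation}\label{e:Y1}
|Y-w\nu|\lec\ve^{1/2}w,\qquad|\nu\cdot Y-w|\lec\ve w,
\end{equation}
and
\begin{equation}\label{e:Y2}
|\xi'\cdot\d_\xi Y|\lec\ve^2w/\rho\quad\mbox{for all unit vectors }\xi,\xi'\perp\nu.
\end{equation}
The choice $Y=w\nu$ gives only $\ve w/\rho$ in \eqref{e:Y2}. We correct it by undoing the rotation of $\nu$ one scale at a time.

For powers of two $r\leq r_2$, let
\[
w_r=\frac1{|F_r|},\qquad n_r=\frac{F_r}{|F_r|},\qquad W_r=w_rn_r.
\]
For $r<r_2$, let
\[
D_r=W_{2r}-W_r,\qquad D_r^\perp=D_r-(D_r\cdot n_r)n_r.
\]
Fix a smooth function $0\leq\eta\leq1$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define
\[
\mu_r=\frac{u\,w_r}r,\qquad\eta_r=\eta\Big(\frac{|D_r^\perp|^2}{\mu_rw_r^2}\Big),\qquad Y=w\nu+\sum_{r<r_2}\eta_rD_r^\perp.
\]
Since $D_r=0$ where $\rho>2r$, the sum is locally finite and $Y$ is smooth.

Fix a point of $\cR$ and write $\Lambda=r/\rho$. Only the terms with $\Lambda\geq1/2$ matter, so any fixed negative power of $\Lambda$ has a bounded sum. By Lemma \ref{l:F}, we have $|D_r|\lec w_r\lec\Lambda^{0.1}w$ and
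\begin{gather*}
|D_r|+r|\nabla D_r|+r|\nabla W_r|\lec\Lambda^{0.1}\ve\,w_r,\\
|n_r-\nu|+r|\nabla n_r|\lec\Lambda^{0.1}\ve,\qquad\Lambda^{-1.1}\lec\mu_r\lec\Lambda^{-0.9}.
\end{gather*}
The cutoff ensures that $|\eta_rD_r^\perp|\lec\mu_r^{1/2}w_r$. Hence
\[
|\eta_rD_r^\perp|\lec w\min\{\Lambda^{0.2}\ve,\Lambda^{-0.35}\}\leq w\,\ve^{1/2}\Lambda^{-0.075}
\]
and
\[
|\nu\cdot\eta_rD_r^\perp|\leq|\nu-n_r|\,|\eta_rD_r^\perp|\lec w\,\ve\Lambda^{-0.25}.
\]
Summing in $r$ gives \eqref{e:Y1}.

For \eqref{e:Y2}, we use $w\nu=W_{r_2}-\sum D_r$ to write
\[
Y=W_{r_2}-\sum_{r<r_2}(D_r\cdot n_r)n_r-\sum_{r<r_2}(1-\eta_r)D_r^\perp.
\]
Since $\rho<r_2^2$ and $\rho^{1/10}\leq\ve$,
\[
|\nabla W_{r_2}|\lec(r_2/\rho)^{-0.8}\,\ve w/\rho\leq\ve^2w/\rho.
\]
In the first sum, since $\xi'\perp\nu$,
\begin{align*}
\big|\xi'\cdot\d_\xi\big((D_r\cdot n_r)n_r\big)\big|&\leq|\nabla(D_r\cdot n_r)|\,|n_r-\nu|+|D_r|\,|\nabla n_r|\\
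&\lec\Lambda^{-0.7}\ve^2w/\rho.
\end{align*}
In the second sum we use $\d_\xi u=0$, which gives $\d_\xi\log\mu_r=\d_\xi\log w_r$. Thus
\[
\big|\d_\xi\big((1-\eta_r)D_r^\perp\big)\big|\lec|\nabla D_r^\perp|+|D_r^\perp|\frac{|\nabla w_r|}{w_r}\lec\Lambda^{-0.8}\ve w/\rho.
\]
This term vanishes near our point unless $|D_r^\perp|\geq\mu_r^{1/2}w_r$ there, which forces $1\lec\Lambda^{0.65}\ve$. So its derivative is always $O(\Lambda^{-0.15}\ve^2w/\rho)$. Summing in $r$ gives \eqref{e:Y2}.
\end{proof}

\begin{lemma}\label{l:V}
For $|\tau|\leq1$, let
\[
V_\tau=\nabla u-\tau u(\nabla L-X)-\frac{\tau^2}2uX,\qquad\kappa_\tau=g^{-\tau}\dv(g^\tau V_\tau).
\]
Then on $\cR$ we have $|V_\tau-\nabla u|\leq|\tau|g/10$ and
\begin{align}
|\kappa_\tau|&\leq C(\tau^2\ve^2+|\tau|\ve^3)\,g/\rho,\label{e:three}\\
\kappa_\tau&\leq C\ve^4g/\rho.\label{e:four}
\end{align}
\end{lemma}

\begin{proof}
For small $\delta_0$ we have $|X|\leq q/6$. Also $|\nabla L|\leq q$ and $uq\lec\delta_0g$, which gives the first estimate. We expand $\kappa_\tau=\tau\nabla L\cdot V_\tau+\dv V_\tau$ using $X\cdot\nabla u=0$, $\dv X=\Delta L-f$ and \eqref{e:bochner}. The terms $\tau\nabla L\cdot\nabla u$ cancel, as do the terms $\tau^2u|\nabla L|^2$, and we are left with
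\[
\kappa_\tau=-u\Big[\frac{\tau^2}2q^2+\Big(1-\frac\tau2\Big)\big(\tau f-\tau^2\,\nabla L\cdot X\big)\Big].
\]
Since $u\sim g\rho$ and $q\lec\ve/\rho$, this gives \eqref{e:three}. The bracket is at least
\[
\frac{\tau^2q^2}4-C|\tau|q\,\frac{\ve^2}\rho\geq-C^2\frac{\ve^4}{\rho^2},
\]
which gives \eqref{e:four}.
\end{proof}

\section{Proof of the Main Theorem}

By lower semicontinuity, $\{\bar\theta<\delta_0\}$ is covered by countably many compact sets satisfying \eqref{e:K}. So it is enough to work on one such set $K$.

Choose $s_0>0$ smaller than the minimum of $u$ on the compact set
\[
\{z:r_2^2/2\leq d_K(z)\leq\min\{r_2^2,10\rho(z)\}\}\subseteq\Omega.
\]
By \eqref{e:Fsize}, $u\lec\rho^{0.9}|F_{r_2}|$ in $\cR$, so $u\to0$ uniformly as $\rho\to0$. Hence for $0<t\leq s_0$,
\begin{equation}\label{e:compact}
\{z\in\cR:d_K\leq5\ell,\ t\leq u\leq s_0\}\quad\mbox{is compact.}
\end{equation}
For $x\in K$, let
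\[
\Gamma(x)=\{z\in\cR:|z-x|<3\ell(z),\ u(z)<s_0\},\qquad z_{x,r}=x+r\,e(x,2r).
\]
There is $0<r_3<r_1/1000$ so that for $x\in K$ and $r\leq r_3$, the ball $B(z_{x,r},r/10)$ lies in $\Gamma(x)$. On this ball, $r/2\leq\ell\leq2r$ and $g\sim\Theta(x,r)$.

\begin{lemma}\label{l:maximal}
There is $C_K<\infty$ so that for all $|\tau|\leq1$ and $\lambda>0$, the set of $x\in K$ for which
\begin{equation}\label{e:bad}
\tau\log\Theta(x,r)>\lambda+C\tau^2J_2(x,r)+C|\tau|J_3(x,r)
\end{equation}
holds for some $r\leq r_3$ has harmonic measure at most $C_K\exp(-\lambda)$.
\end{lemma}

\begin{proof}
Follow a trajectory of $V_\tau$ at unit speed, starting in $\Gamma(x)$. Then $u$ increases, and by \eqref{e:q}, $\ell$ increases at rate at least $1/2$. So the inequality $|z-x|<3\ell$ persists. By \eqref{e:compact}, the trajectory reaches the compact piece of hypersurface
\[
\Sigma_*=\{z\in\cR:d_K\leq3\ell,\ u=s_0\},
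\]
and it does so transversally. Integrating along trajectories, we obtain a smooth function $\Psi$ on $\bigcup_{x\in K}\Gamma(x)$ with $V_\tau\cdot\nabla\Psi=\kappa_\tau$ and with boundary values $0$ on $\Sigma_*$. The field
\[
Z=\exp(-\Psi)\,g^\tau V_\tau
\]
is then divergence free, and its flux through $\Sigma_*$ is bounded uniformly in $\tau$.

Using $\ell$ as the parameter along a trajectory, we get from \eqref{e:three}, \eqref{e:slow} and \eqref{e:hardy} that
\[
|\Psi|\lec1+\tau^2J_2(x,r)+|\tau|J_3(x,r)\quad\mbox{on }B(z_{x,r},r/10).
\]
Let $\Sigma_{x,r}$ be the part of the level surface $\{u=u(z_{x,r})\}$ in this ball. Its area is comparable to $r^d$, since $\nu$ varies by $O(\delta_0)$ in the ball. If \eqref{e:bad} holds with a large enough $C$, then
\begin{equation}\label{e:flux}
\int_{\Sigma_{x,r}}Z\cdot\nu\,d\sigma\gec\exp(\lambda)\,\Theta(x,r)r^d\gec\exp(\lambda)\,\omega(B(x,50r)).
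\end{equation}

By the $5r$-covering theorem, there are pairs $(x_i,r_i)$ satisfying \eqref{e:bad} such that the balls $B(x_i,10r_i)$ are disjoint and the balls $B(x_i,50r_i)$ cover the set in the lemma. No trajectory meets two of the surfaces $\Sigma_{x_i,r_i}$. Indeed, its length between them would be at most $4\max\{r_i,r_j\}$, by the growth of $\ell$. This would give $|x_i-x_j|<10\max\{r_i,r_j\}$.

The flow therefore carries these surfaces to disjoint subsets of $\Sigma_*$, and it preserves the flux of $Z$. Summing \eqref{e:flux} over $i$ proves the lemma.
\end{proof}

\begin{proof}[Proof of part (a)]
Apply the lemma with $\tau=\pm2^{-i}$ and $\lambda=\lambda_0+2\log(i+1)$ for all $i\geq0$. The exceptional sets have total measure $\lec C_K\exp(-\lambda_0)$. So for $\omega$-a.e. $x\in K$ there is $\lambda_0=\lambda_0(x)$ such that for all $i\geq0$ and $r\leq r_3$,
\[
|\log\Theta(x,r)|\leq CJ_3+C2^{-i}J_2+2^i\big(\lambda_0+2\log(i+1)\big).
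\]
Choose $i$ with $4^i\sim(10+J_2)/\log\log(10+J_2)$. If $\log\log(10+J_2)\geq\lambda_0$, we obtain \eqref{e:main}. Otherwise the last two terms are bounded in terms of $\lambda_0$. The radii $r_3<r<1$ are absorbed into $C_x$.
\end{proof}

\begin{proof}[Proof of part (b)]
Suppose the statement fails. By Egorov's theorem, we may take $K$ so that $\omega(K)>0$, $J_4(\cdot,0)$ is bounded on $K$, and $\Theta(x,2^{-k})$ tends uniformly on $K$ either to $0$ or to $\infty$. We use $\tau>0$ in the first case and $\tau<0$ in the second. By \eqref{e:gTheta}, for each such $\tau$,
\begin{equation}\label{e:tozero}
g^\tau\to0\quad\mbox{uniformly as }u\to0\mbox{ in }\cR.
\end{equation}

We first check that
\begin{equation}\label{e:carleson}
\int_\cR\ve^4\frac g\rho\,dz<\infty.
\end{equation}
By \eqref{e:gTheta}, $g(z)\rho(z)^d$ is at most a constant times the harmonic measure of the set of $y$ with $|y-z|<11\rho(z)$ and $d_K(y)<\rho(z)$. Fix $y$, and let $x\in K$ be closest to it. Every $z$ related to $y$ in this way has $\rho(z)\leq|z-x|\leq12\rho(z)$, so $\ve(z)\lec\ve(x,|z-x|)$. By Fubini's theorem, the integral in \eqref{e:carleson} is at most
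\[
C\sup_{x\in K}\int_0^1\ve(x,t)^4\,\frac{dt}t,
\]
which is finite by \eqref{e:hardy}.

On $\cR$, define the cutoffs
\[
\chi=\min\{1,(5-d_K/\ell)_+\},\qquad\zeta_t=\min\{1,(u/t-1)_+\}.
\]
Where $0<\chi<1$ we have $\ell\nabla\chi=(d_K/\ell)\nabla\ell-\nabla d_K$ and $4<d_K/\ell<5$. So \eqref{e:q} gives
\begin{equation}\label{e:lateral}
g|\nabla\chi|\lec\nabla u\cdot\nabla\chi\quad\mbox{a.e.}
\end{equation}
For $0<t<s\leq s_0/2$, the function $\chi(\zeta_t-\zeta_s)$ is Lipschitz with compact support in $\cR$, by \eqref{e:compact}. Hence, for every smooth field $Z$ on $\cR$,
\begin{equation}\label{e:parts}
\int\chi Z\cdot\nabla\zeta_s=\int\chi Z\cdot\nabla\zeta_t+\int(\zeta_t-\zeta_s)(Z\cdot\nabla\chi+\chi\dv Z).
\end{equation}
Let
\[
m(t)=\int\chi\nabla u\cdot\nabla\zeta_t=\frac1t\int_{\{t<u<2t\}}\chi g^2.
\]
Taking $Z=\nabla u$ in \eqref{e:parts} shows that $m$ is nondecreasing and that
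\begin{equation}\label{e:m}
m(s)=m(0+)+\int(1-\zeta_s)\nabla u\cdot\nabla\chi.
\end{equation}

We claim that $m(0+)\gec\omega(K)$. Let $t$ be small and $x\in K$. The polygonal path through the points $z_{x,2^{-k}}$, $2^{-k}\leq r_3$, contains a point $z$ with $u(z)=3t/2$, and by \eqref{e:tilt} we have $|z-x|\leq2\rho(z)$. On $B(z,\rho(z)/10)$ we have $\chi=1$ and $t<u<2t$. So the part of $m(t)$ coming from $B(x,3\rho(z))$ is at least
\[
c\,g(z)\rho(z)^d\gec\omega(B(x,15\rho(z))).
\]
The $5r$-covering theorem now proves the claim.

Fix $s$ so small that $g^\tau\leq1$ on $\cR\cap\{u<2s\}$. This condition depends only on the sign of $\tau$. Take $Z=g^\tau V_\tau$ in \eqref{e:parts} and let $t\to0$. The first integral on the right tends to zero, by \eqref{e:tozero} and because $m(t)\leq m(s)$. Using \eqref{e:four}, we get
\[
\int\chi g^\tau V_\tau\cdot\nabla\zeta_s\leq\int(1-\zeta_s)g^\tau V_\tau\cdot\nabla\chi+C\int_{\cR\cap\{u<2s\}}\ve^4\frac g\rho.
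\]
Now let $\tau\to0$. In both limits, dominated convergence is justified by \eqref{e:lateral} and \eqref{e:m}. Comparing the result with \eqref{e:m}, we find
\[
\omega(K)\lec m(0+)\lec\int_{\cR\cap\{u<2s\}}\ve^4\frac g\rho.
\]
By \eqref{e:carleson}, the right side tends to zero with $s$. This contradicts $\omega(K)>0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
If $\bar\theta(x)<\delta_0$, then (1) follows on dividing \eqref{e:main} by $\log(1/r)$. If $\bar\theta(x)\geq\delta_0$, it holds with $C=d\,\delta_0^{-3}$, since the local dimensions of any finite measure lie in $[0,d+1]$ almost everywhere. Part (2) follows from (b), since the set where a finite measure has positive upper $d$-density has $\sigma$-finite $\cH^d$-measure \cite[Theorem 6.9]{Mat95}. Finally, if $J_6(x,0)<\infty$, H\"older's inequality gives $J_3\lec_x(\log\frac1r)^{1/2}$ and $J_2\lec_x(\log\frac1r)^{2/3}$, so (3) follows from \eqref{e:main}.
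\end{proof}

\section{Proof of Theorem \ref{t:sharp}}

From now on $d\geq2$. Let $e=e_{d+1}$, $N=d+5$, and
\[
h(z)=\pm\d_e^N|z+e|^{1-d}.
\]
This function is harmonic away from $-e$, and $|\nabla^mh(z)|\lec_m|z+e|^{-N}$ for $|z+e|\geq1/4$.

For small $s$, let $u_s=z\cdot e+sh$. The zero set $\Sigma_s$ of $u_s$ in the slab $\{|z\cdot e|<1/2\}$ is a graph over $\R^d$. Let
\[
\cE(s)=\int_{\Sigma_s}|\nabla u_s|\log|\nabla u_s|\,d\sigma.
\]
The following is a version of Wolff's third order computation \cite{Wol95}.

\begin{lemma}\label{l:bump}
We have $\cE''(0)=0$ and $\cE'''(0)\neq0$.
\end{lemma}

\begin{proof}
Define $g$, $\nu$ and $L$ from $u_s$. The Rellich field $2(\d_eu_s)\nabla u_s-g^2e-e$ is divergence free and is $O(|z|^{-N})$ above $\Sigma_s$. Hence $\int_{\Sigma_s}(g^2-1)\,\nu\cdot e\,d\sigma=0$, and therefore
\[
\cE(s)=\int_{\Sigma_s}g\,\big(L-(\nu\cdot e)\sinh L\big)\,d\sigma.
\]
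Let $\nabla'$ be the gradient in the first $d$ variables. To leading order, $L$ is $s\,\d_eh$ and $1-\nu\cdot e$ is $\frac12s^2|\nabla'h|^2$, and the errors decay like $|z|^{-N}$. Thus
\[
\cE(s)=-\frac{s^3}6\int_{\R^d}\big((\d_eh)^3-3\,\d_eh\,|\nabla'h|^2\big)+O(s^4).
\]
On $\R^d$, the Fourier transform $\psi$ of $\d_eh$ is a nonzero real multiple of $|\xi|^N\exp(-|\xi|)$, and that of $\nabla'h$ is $-i\psi\,\xi/|\xi|$. After symmetrization, the last integral is a positive multiple of
\[
\int_{\xi_1+\xi_2+\xi_3=0}\psi(\xi_1)\psi(\xi_2)\psi(\xi_3)\Big(1+\sum_{i<j}\frac{\xi_i\cdot\xi_j}{|\xi_i||\xi_j|}\Big)\,d\xi_1d\xi_2.
\]
If $\alpha_1,\alpha_2,\alpha_3$ are the angles of the triangle with sides $\xi_1,\xi_2,\xi_3$, the factor in parentheses is
\[
1-\sum_i\cos\alpha_i=-4\prod_i\sin\frac{\alpha_i}2.
\]
Since $d\geq2$, this is negative almost everywhere.
\end{proof}

We construct $\Omega^\varsigma$, where $\varsigma\in\{+1,-1\}$ is fixed. Choose the sign of $h$ so that $\varsigma\cE'''(0)<0$. We will choose a large constant $M$, then a small constant $\lambda\leq1/100$, and then an upper bound for $\delta$, all depending only on $d$. Until the end of Lemma \ref{l:moment}, implicit constants are independent of $\lambda$ and $\delta$.

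\begin{definition}
Let $\Omega\ni0$ be a bounded domain with smooth boundary $\Sigma$. Let $u$ be harmonic in $\R^{d+1}$ outside a finite set, and equal in $\Omega$ to the Green function with pole $0$. As before, write $g=|\nabla u|$ and $\nu=\nabla u/g$. We say that $(\Omega,u)$ is {\it $(r,\delta)$-admissible} if for all $y,\tilde y\in\Sigma$:
\begin{enumerate}
\item[(i)] $u$ is harmonic and $|\nabla^2u|\leq M\delta g(y)/r$ in $B(y,r/2)$;
\item[(ii)] $g(\tilde y)\leq2(1+|y-\tilde y|/r)\,g(y)$;
\item[(iii)] if $|y-\tilde y|\leq\delta^{-1/2}r$, then $y$ and $\tilde y$ are joined in $\Sigma$ by a curve of length at most $2|y-\tilde y|$.
\end{enumerate}
\end{definition}

By (i) and Taylor's formula, $\pm u>0$ in $B(y\pm\frac r4\nu(y),\frac r4)$. So these two tangent balls lie in $\Omega$ and in $\overline\Omega^c$ respectively. Also, the curvatures of $\Sigma$ are at most $M\delta/r$.

Now suppose that $(\Omega,u)$ is $(R,\delta')$-admissible, where $\delta\leq\delta'\leq2\delta$, and let $r=\lambda R$. Let $\{y_j\}$ be a maximal $r$-separated subset of $\Sigma$, and let $O_j$ be a rotation taking $\nu(y_j)$ to $e$. Given numbers $|s_j|\leq\delta$, set
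\[
u'=u+v,\qquad v(z)=\sum_js_j\,r\,g(y_j)\,h\Big(\frac{O_j(z-y_j)}r\Big).
\]
The $j$th pole is $y_j-r\nu(y_j)$, which is at distance $r$ from $\Omega$. If $y\in\Sigma$, the distance from this pole to $B(y,3r/4)$ is at least $r/4$, and also at least $c(r+|y-y_j|)$. So (ii) gives, on $B(y,3r/4)$,
\begin{equation}\label{e:v}
r^{m-1}|\nabla^mv|\lec_m\delta g(y)\sum_j\Big(1+\frac{|y-y_j|}r\Big)^{1-N}\lec\delta g(y).
\end{equation}
These constants do not depend on $M$.

For $y\in\Sigma$, let $\gamma_y(t)$ be the gradient line of $u$ through $y$, parametrized so that $u(\gamma_y(t))=t$. For $|t|\leq rg(y)/4$ it stays in $B(y,r/2)$, and these arcs foliate a collar of $\Sigma$. By \eqref{e:v}, $u'$ is increasing along each arc and vanishes at exactly one point $\pi(y)$ of it. Let $g'=|\nabla u'|$. By (i), \eqref{e:v} and the implicit function theorem,
\begin{equation}\label{e:pi}
|\pi(y)-y|\lec\delta r,\qquad|D\pi-I|\lec\delta,\qquad g'(\pi(y))=(1+O(\delta))g(y).
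\end{equation}
Let $\Omega'$ be the domain obtained by moving $\Sigma$ to $\Sigma'=\pi(\Sigma)$ within the collar. The only pole of $u'$ in $\overline{\Omega'}$ is $0$, so $u'$ is the Green function of $\Omega'$.

\begin{lemma}\label{l:step}
The pair $(\Omega',u')$ is $(r,\delta)$-admissible.
\end{lemma}

\begin{proof}
On $B(\pi(y),r/2)$ we have
\[
|\nabla^2u'|\leq2(2M\lambda+C_0)\,\delta g'(\pi(y))/r,
\]
where $C_0$ comes from \eqref{e:v}. So (i) holds if we take $M=4C_0$.

Consider two points of $\Sigma'$ at distance $t$. Suppose first that $t\leq\delta^{-1/2}r$. By \eqref{e:pi} and (iii) for $\Sigma$, they are joined in $\Sigma'$ by a curve of length at most $8t$. Along a shortest such curve, (i) shows that the unit tangent and $\log g'$ vary by $O(\delta^{1/2})$. This gives (iii), and also (ii) for these points. If $t>\delta^{-1/2}r$, then by \eqref{e:pi} and (ii) for $\Sigma$, the ratio of the values of $g'$ is at most $4(1+2\lambda t/r)\leq2(1+t/r)$.
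\end{proof}

Let $\omega=g\sigma$ and $\omega'=g'\sigma$ be the harmonic measures on $\Sigma$ and $\Sigma'$, and set
\[
I(\tau)=\int_\Sigma g^\tau\,d\omega,\qquad I'(\tau)=\int_{\Sigma'}(g')^\tau\,d\omega'.
\]
We now choose the $s_j$ independently at random, equal to $\delta$ with probability $1/3$ and to $-\delta/2$ with probability $2/3$. Thus
\[
\bE s_j=0,\qquad\bE s_j^2=\delta^2/2,\qquad\bE s_j^3=\delta^3/4.
\]

\begin{lemma}\label{l:moment}
There are $c_1,c_2>0$ so that, if $\lambda$ and $\delta$ are small enough and $0<\varsigma\tau\leq c_1\delta$, then
\[
\bE I'(\tau)\leq(1-2c_2|\tau|\delta^3)\,I(\tau).
\]
\end{lemma}

\begin{proof}
The gradient flow of $u$ preserves the flux of $\nabla u$. Hence $\omega'$ is the image under $\pi$ of the measure $k\omega$, where
\[
k(y)=\frac{|\nabla u'|^2}{\nabla u\cdot\nabla u'}(\pi(y))=1+O(\delta).
\]
Let $Q_y=k(y)\log\big(g'(\pi(y))/g(y)\big)$. By \eqref{e:pi},
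\begin{equation}\label{e:expand}
I'(\tau)=\int g^\tau k\,d\omega+\tau\int g^\tau Q_y\,d\omega(y)+O(\tau^2\delta^2)I(\tau).
\end{equation}

To estimate the first integral, extend $g^\tau$ from $\Sigma$ to a function $\phi$ on the collar which is constant on each arc $\gamma_y$. By (i), $|\nabla\phi|\lec|\tau|\lambda\delta\phi/r$. We have $\dv(\phi\nabla u')=\nabla\phi\cdot\nabla v$, and the layer between $\Sigma$ and $\Sigma'$ has thickness $O(\delta r)$. So the divergence theorem and \eqref{e:v} give
\[
\int g^\tau k\,d\omega=\int_{\Sigma'}\phi\,d\omega'=\int_\Sigma g^\tau(g+\d_\nu v)\,d\sigma+O(|\tau|\lambda\delta^3)I(\tau).
\]
Since $\bE v=0$,
\begin{equation}\label{e:first}
\bE\int g^\tau k\,d\omega=\big(1+O(|\tau|\lambda\delta^3)\big)I(\tau).
\end{equation}

For the second integral, regard $Q_y$ as a function of $s=(s_j)$. It vanishes at $s=0$. By \eqref{e:v} and the implicit function theorem, the fourth derivative of $t\mapsto Q_y(ts)$ is $O(\delta^4)$ on $[0,1]$. Taylor's formula and independence give
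\begin{equation}\label{e:taylor}
\bE Q_y=\sum_j\Big(\frac{\delta^2}4\d_j^2Q_y(0)+\frac{\delta^3}{24}\d_j^3Q_y(0)\Big)+O(\delta^4),
\end{equation}
where $\d_j=\d/\d s_j$. We claim that for $m=2,3$,
\begin{equation}\label{e:model}
\int g^\tau\d_j^mQ_y(0)\,d\omega(y)=g(y_j)^{1+\tau}r^d\big(\cE^{(m)}(0)+O(\lambda\delta+\delta^2)\big).
\end{equation}

To prove this, normalize so that $y_j=0$, $r=1$, $O_j=I$ and $\nabla u(0)=e$. By implicit differentiation, $\d_j^mQ_y(0)$ is a homogeneous polynomial of degree $m$ in the quantities $\nabla^ih(y)/g(y)$, $0\leq i\leq m$. Its coefficients are universal polynomials in the quantities $\nabla^iu(y)/g(y)$, $1\leq i\leq m+1$. For $i\geq2$ the latter are $O(\lambda\delta)$, by (i) and interior estimates. If $u$ were $z\cdot e$, the left side of \eqref{e:model} would be exactly $\cE^{(m)}(0)$.

By (i) and (iii), $\Sigma\cap B(0,\delta^{-1/2})$ is a graph over a subset of $\R^d$ containing the ball of radius $\delta^{-1/2}/2$ about $0$. On this graph,
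\[
|\nabla u(y)-e|\lec\lambda\delta|y|,\qquad|y\cdot e|\lec\lambda\delta|y|^2.
\]
So the integrand, including the area element, differs there from the flat one by $O(\lambda\delta(1+|y|)^{2-2N})$. This contributes $O(\lambda\delta)$. For $|y|\geq\delta^{-1/2}/2$, both integrands are $O(|y|^{4-2N})$ by (ii). Since $\sigma(\Sigma\cap B(0,t))\lec t^{d+1}$ for $t\geq1$, this part contributes $O(\delta^2)$. This proves \eqref{e:model}.

We have $\sum_jg(y_j)^{1+\tau}r^d\sim I(\tau)$. Combining \eqref{e:expand}--\eqref{e:model} with Lemma \ref{l:bump} and our choice of sign, we get
\[
\frac{\bE I'(\tau)}{I(\tau)}\leq1-c|\tau|\delta^3+C|\tau|\big(\lambda\delta^3+\delta^4+|\tau|\delta^2\big).
\]
The lemma follows by taking $\lambda$, $c_1$ and $\delta$ small.
\end{proof}

We now fix $\lambda$ and iterate. The unit ball with its Green function is $(R_0,\delta)$-admissible if $R_0$ is small. Let
\[
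R_k=\lambda^kR_0,\qquad\beta_k=\delta(k+1)^{-a},\qquad\tau_k=\varsigma c_1\beta_k.
\]
Lemma \ref{l:step} produces random $(R_k,\beta_k)$-admissible pairs $(\Omega_k,u_k)$. We write $\Sigma_k$, $g_k$, $\nu_k$ and $I_k$ for the associated objects. Since $\beta_k$ is nonincreasing, Lemma \ref{l:moment} applies with $\tau=\tau_k$ at each of the first $k$ steps. Put
\[
b_k=c_2|\tau_k|\,k\beta_k^3\sim\delta^4k^{1-4a}\qquad(k\geq1).
\]
Then $\bE I_k(\tau_k)\lec\exp(-2b_k)$. Since $a<1/4$, we can fix an outcome for which
\begin{equation}\label{e:sum}
\sum_k\exp(b_k)\,I_k(\tau_k)<\infty.
\end{equation}

Let $f_k$ be the signed distance to $\Sigma_k$, positive in $\Omega_k$. By \eqref{e:pi}, $f_k$ converges uniformly to a function $f$ with $|f-f_k|\lec\beta_kR_{k+1}$. Let $\Omega=\{f>0\}$. It is the increasing union of the connected sets $\{f_k>R_k/8\}$, so it is a bounded domain. We have $|\nabla^2f_k|\lec\beta_k/R_k$ where $|f_k|<R_k/4$. Therefore
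\begin{equation}\label{e:flat}
\theta(x,r)\lec\beta_k\quad\mbox{for }x\in\d\Omega,\ R_{k+1}/10\leq r\leq R_k/10.
\end{equation}

Let $u$, $\omega$ and $\Theta$ now refer to $\Omega$, with pole $0$. We claim that for large $k$,
\begin{equation}\label{e:compare}
\Theta(x,R_k)\sim g_k(y)\quad\mbox{if }x\in\d\Omega,\ y\in\Sigma_k,\ |x-y|\leq2R_k.
\end{equation}
The only pole of $u_m$ in $\overline\Omega$ is $0$, and $|u_m|\lec2^mR_m$ on $\d\Omega$ by (i) and \eqref{e:pi}. So $u_m\to u$ in $\Omega$ by the maximum principle.

Let $z=y+R_k\nu_k(y)/8$, so that $u_k(z)\sim R_kg_k(y)$. For $m\geq k$, let $y^m\in\Sigma_m$ be the image of $y$ under the successive maps $\pi$. Then $f_m(z)\sim R_k\sim|z-y^m|$. So the distance from $z$ to the pole attached to a net point $y_j\in\Sigma_m$ is at least $c(R_{m+1}+|y^m-y_j|)$. As in \eqref{e:v},
\[
|u_{m+1}(z)-u_m(z)|\lec\delta R_{m+1}g_m(y^m)\lec\delta(2\lambda)^{m-k}R_kg_k(y).
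\]
Summing in $m$ gives $u(z)\sim R_kg_k(y)$. On the other hand, \eqref{e:flat} lets us apply Lemmas \ref{l:linear} and \ref{l:F} with $K=\d\Omega$, and they give $u(z)\sim R_k\Theta(x,R_k)$. This proves \eqref{e:compare}.

Cover $\d\Omega$ by balls of radius $2R_k$ centered on a maximal $R_k$-separated subset of $\Sigma_k$. By \eqref{e:compare} and doubling, for large $k$,
\[
\int\Theta(x,R_k)^{\tau_k}\,d\omega(x)\lec I_k(\tau_k).
\]
By \eqref{e:sum}, $\exp(b_k)\,\Theta(x,R_k)^{\tau_k}\to0$ for $\omega$-a.e. $x$. Thus, for such $x$ and all large $k$,
\[
\varsigma\log\Theta(x,R_k)\leq-c_2k\beta_k^3.
\]
For $R_{k+1}\leq r\leq R_k$ and large $k$, we have $\Theta(x,r)\sim\Theta(x,R_k)$ and $k\sim\log(1/r)$. Together with \eqref{e:flat}, and after replacing $\delta$ by a small multiple of itself, this proves Theorem \ref{t:sharp}.\qed

\end{document}
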